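# Sebő's 8/9 conjecture and a 10/7-approximation for half-integral TSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every 3-edge-connected graph with nonnegative edge costs has a tour costing at most 8/9 of its total edge cost. This settles Sebő's uniform cover conjecture; the best previous constant was 17/18. We also round every half-integral solution of the subtour LP to a tour costing at most 10/7 < 1.4286 times as much; the best previous factor was 1.49776. Both tours can be found in deterministic polynomial time. The proofs extend the perfect-matching averaging of Boyd, Sitters, van der Ster and Stougie from unit costs to arbitrary costs.

## 1. Introduction

Graphs have at least two vertices and no loops, but may have parallel edges. We write δ(S) for the set of edges leaving a vertex set S, d(S) = |δ(S)|, and d_F(S) = |F ∩ δ(S)|. A *tour* is a multiset of edges that forms a connected spanning multigraph with all degrees even. For metric costs, a tour can be shortcut to a Hamiltonian cycle of no greater cost.

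The *subtour polytope* consists of the vectors x ≥ 0 with x(δ(v)) = 2 for all vertices v and x(δ(S)) ≥ 2 for all nonempty proper vertex sets S. The four-thirds conjecture says that for every such x and all costs c ≥ 0, some tour costs at most (4/3)c·x. Wolsey [20] proved the factor 3/2, and the best general factor is 3/2 − 10⁻³⁴ [14, 8]. We study the first two cases of the conjecture with arbitrary costs.

**Uniform covers.** The all-2/3 vector of a 3-edge-connected cubic graph lies in the subtour polytope. This led to Sebő's conjecture that the all-8/9 vector is a convex combination of tours ([19, 4]; see also [10, Conjecture 2]). Wolsey's argument gives the constant 1. Haddadan, Newman and Ravi [10] obtained 18/19, and Haddadan and Newman [9] obtained 17/18. We prove the conjecture, without assuming that the graph is cubic.

**Theorem 1.** *Let G = (V,E) be 3-edge-connected. For all costs c ≥ 0, a tour of cost at most (8/9)c(E) can be found in deterministic polynomial time. Moreover, the all-8/9 vector is a convex combination of incidence vectors of tours of G.*

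This gives a 4/3-approximation for node-weighted TSP on 3-edge-connected cubic graphs, improving the 7/5 of [10]. Indeed, if c(uv) = p(u) + p(v) with p ≥ 0, then c(E) = 3p(V), while every tour costs at least 2p(V).

**Half-integral points.** Schalekamp, Williamson and van Zuylen [18] conjectured that the worst integrality gap is attained at points with all coordinates in {0, 1/2, 1}. For these points, Karlin, Klein and Oveis Gharan [13] proved the factor 1.49993. Gupta et al. [7] improved it, and the current record is 1.49776, by Klein and Taziki [15] (see also [12]). Better factors were known for subclasses: 10/7 for square points [4], 4/3 for cycle cut instances [11], and 1.4671 + O(1/n) when there is no proper minimum cut [15].

**Theorem 2.** *For every half-integral point x of the subtour polytope and all costs c ≥ 0, a tour of cost at most (10/7)c·x can be found in deterministic polynomial time.*

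Theorem 2 does not reach the conjectured factor 4/3, which remains open for half-integral points.

**Method.** Boyd, Sitters, van der Ster and Stougie [5] treat unweighted cubic graphs. They write the all-1/3 vector as a convex combination of perfect matchings, delete a matching, join the remaining components by doubled edges, and bound the average size of the result.

With arbitrary costs, the cheapest way to join the components is a minimum spanning tree. Its cost is an integral, over cost thresholds, of numbers of components. The property that each edge survives with probability 2/3 is preserved under contraction, so we can count components separately at each threshold. This yields a bound (Proposition 5) in which cuts with two or three edges are especially cheap.

It then remains to thin the graph before averaging. For Theorem 1, deleting a fifth of the edges by weight suffices. For Theorem 2 we prove the following structural result.

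**Theorem 3.** *Let G be 4-regular and 4-edge-connected, and let 𝓛 be a laminar family of vertex sets with d(S) = 4 for all S ∈ 𝓛. Then one can find in polynomial time a 2-edge-connected spanning subgraph H with d_H(S) ≤ 3 for all S ∈ 𝓛.*

Subgraphs use each edge at most once. We use four standard facts.

* **Matchings.** In a bridgeless cubic graph, the all-1/3 vector is a convex combination of perfect matchings. This follows from Edmonds' matching polytope theorem; see [5, Lemma 1]. The combination can be computed in polynomial time [1].
* **st-orders** [16]. If st is an edge of a block B, the vertices of B can be ordered with s first and t last so that every other vertex has an earlier and a later neighbour.
* **T-joins** [6]. If G is k-edge-connected and |T| is even, a cheapest T-join costs at most c(E)/k. It can be found in polynomial time.
* **Uncrossing.** If δ(Y) and δ(Z) are minimum cuts and the four sets Y∩Z, Y∖Z, Z∖Y, V∖(Y∪Z) are nonempty, then each of them defines a minimum cut.

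## 2. Averaging at every cost threshold

An edge set is *even* if all its degrees are even. Call a random even edge set *balanced* if it contains each edge with probability 2/3. Let κ(C) be the number of components of the spanning subgraph with edge set C, counting isolated vertices.

**Lemma 4.** *Let H be 2-edge-connected.*

*(a) H has a balanced random even set whose distribution can be listed in polynomial time.*

*(b) Put τ(3) = 1/3 and τ(j) = 2/3 for j ≠ 3. Every balanced random even set C of H satisfies*
$$2\,\mathbb E[\kappa(C)-1]\le \sum_{v}\tau(d_H(v)).$$

*Proof.* (a) Replace each vertex v by a cycle of length d_H(v), attaching one original edge to each vertex of the cycle. The result is cubic and bridgeless. Choose a random perfect matching with all marginals 1/3, and let C consist of the original edges outside it. The complement of the matching is a union of disjoint cycles, so it meets every cut evenly. Hence C is even in H.

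(b) Fix a root vertex. In each block B, let s be the vertex nearest the root. Choose an edge st of B and an st-order of B.

For v ≠ s,t, let I_v and O_v be the sets of edges of B from v to earlier and to later vertices, respectively. Let O_t consist of the chosen edge st, and let I_t consist of the other edges of B at t. All these sets are nonempty, as B is not a bridge. Each vertex other than the root receives such sets in exactly one block.

Consider a component of (V(B), C ∩ E(B)) that does not contain s. Its first vertex v has C ∩ I_v = ∅, and its last vertex u has C ∩ O_u = ∅. The latter also holds for u = t, because the component does not contain s. Graphic rank is additive over blocks, so there are κ(C) − 1 such components in total. Thus
$$2(\kappa(C)-1)\le\sum_{v\ne\text{root}}\big(\mathbf 1[C\cap I_v=\emptyset]+\mathbf 1[C\cap O_v=\emptyset]\big).$$
Each event on the right has probability at most 1/3.

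A vertex v of degree 3 lies in only one block, so one of I_v, O_v has two edges. The degree of v in C is 0 or 2 and has mean 2, so it is always 2. Hence C always meets that two-edge set, and v contributes at most 1/3. ∎

The last step, that two edges at a vertex of degree 3 are never both missing, is the observation behind the removable pairs of Mömke and Svensson [17].

Now let G = (V,E) be connected, with costs c ≥ 0. For t ≥ 0, let E_t = {e : c_e ≤ t}, and let 𝒫_t be the partition of V into the components of (V,E_t). For S ≠ V, let y_S be the length of the interval {t ≥ 0 : S ∈ 𝒫_t}. The sets with y_S > 0 are the *clusters*. They form a laminar family, and all sums over S below range over clusters.

Define
$$r_e=c_e-\tfrac12\sum_{S:\,e\in\delta(S)}y_S .$$
An edge e leaves at most two parts of 𝒫_t when t < c_e, and none when t ≥ c_e. Hence r_e ≥ 0. For every F ⊆ E,
$$c(F)=r(F)+\tfrac12\sum_S y_S\,d_F(S).\tag{1}$$

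Put φ(j) = j/3 + τ(j). Then
$$\varphi(2)=\varphi(3)=\tfrac43,\qquad \varphi(j)\le\tfrac{j+2}{3}\ \text{ for all } j.$$

**Proposition 5.** *Given a 2-edge-connected spanning subgraph H of G, one can find in polynomial time a tour of G of cost at most*
$$\tfrac23\,r(E)+\sum_S y_S\,\varphi(d_H(S)).$$

*Proof.* Take C ⊆ E(H) from Lemma 4(a). Starting from C, run Kruskal's algorithm in G to obtain a cheapest set F such that (V, C ∪ F) is connected. Then C together with two copies of F is a tour.

Exactly κ(C ∪ E_t) − 1 edges of F cost more than t, so
$$c(F)=\int_0^\infty(\kappa(C\cup E_t)-1)\,dt.\tag{2}$$

Fix t with |𝒫_t| ≥ 2. In H, identify each part of 𝒫_t to one vertex and delete loops. The resulting graph is 2-edge-connected. The image of C is a balanced random even set in it, with κ(C ∪ E_t) components. By Lemma 4(b),
$$2\,\mathbb E[\kappa(C\cup E_t)-1]\le\sum_{S\in\mathcal P_t}\tau(d_H(S)).$$
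Integrating gives 𝔼[2c(F)] ≤ Σ_S y_S τ(d_H(S)). By (1),
$$\mathbb E[c(C)]=\tfrac23c(H)\le\tfrac23r(E)+\tfrac13\sum_S y_S\,d_H(S).$$
Add the two bounds, and take the best of the polynomially many choices of C. ∎

## 3. Proof of Theorem 1

The existence statement in the next lemma is due to Boyd and Legault [3]. We use their edge-removal reduction and make it run in polynomial time by adjusting weights, in the spirit of [2].

**Lemma 6.** *Let G be 3-edge-connected, with edge weights w ≥ 0. One can find in polynomial time a set D ⊆ E such that G − D is 2-edge-connected and w(D) ≥ w(E)/5.*

*Proof.* **Reduction to cubic graphs.** Replace each vertex of degree k ≥ 4 by a prism C_k □ K₂. Subdivide every edge of one of its two k-cycles, and attach the k original edges to the subdividing vertices, one to each. New edges have weight 0.

The resulting cubic graph is 3-edge-connected. A cut separating two non-subdividing vertices of one prism has at least three edges. Any other cut either induces a cut of G that is no larger, or has a side consisting only of subdividing vertices. In the last case it has three edges if that side is one vertex, and at least four otherwise. Contracting the prisms turns a solution for this graph into one for G.

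**Cubic graphs.** We use induction on |V|. If |V| = 2, delete the heaviest of the three edges. Otherwise G is simple. Choose an inclusion-minimal set Y with |Y| ≥ 2 and d(Y) = 3. Each vertex z ∈ Y has at most one edge in δ(Y), since otherwise d(Y − z) ≤ 2. Let e = uv be a heaviest edge inside Y.

No 3-edge cut δ(Z) with at least two vertices on each side contains e. Otherwise, by the minimality of Y, all four sets in the uncrossing fact would be nonempty. Then d(Y∩Z) = d(Y∖Z) = 3, which would make d(Y) even.

Delete e and suppress u and v, creating edges f_u and f_v. The resulting cubic graph G′ is 3-edge-connected. Indeed, given a cut of G′ with at most two edges, place u on the side of an end of f_u, and v on the side of an end of f_v. This gives a cut of G with at most two edges other than e, which is of the kind just excluded.

For z ∈ {u,v}, let α_z ≥ β_z be the weights of the two edges at z other than e. One of them lies inside Y, so β_z ≤ w_e. Set w′(f_z) = max(α_z − w_e, 0) and keep all other weights. Then α_z + β_z − w′(f_z) ≤ 2w_e, so
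$$w'(E(G'))\ge w(E)-5w_e.$$

Obtain D′ for (G′,w′) by induction, and discard its edges of weight zero.

* If D′ contains neither f_u nor f_v, put D = D′ + e. Then G − D is a subdivision of G′ − D′.
* Otherwise, form D by replacing each f_z ∈ D′ with the corresponding edge of weight α_z = w′(f_z) + w_e. Then G − D is a subdivision of G′ − D′ together with one ear, possibly closed, through e.

In both cases G − D is 2-edge-connected, and w(D) ≥ w′(D′) + w_e ≥ w(E)/5. ∎

*Proof of Theorem 1.* Call a cluster S *large* if d(S) ≥ 4. Let w_e be the sum of y_S over the large clusters with e ∈ δ(S). Lemma 6 gives a 2-edge-connected spanning subgraph H with
$$\sum_{S\text{ large}}y_S\,d_H(S)\le\tfrac45\sum_{S\text{ large}}y_S\,d(S).$$
Since 4k/15 + 2/3 ≤ 4k/9 for k ≥ 4,
$$\sum_{S\text{ large}}y_S\,\varphi(d_H(S))\le\sum_{S\text{ large}}y_S\Big(\tfrac4{15}d(S)+\tfrac23\Big)\le\tfrac49\sum_{S\text{ large}}y_S\,d(S).$$
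Every other cluster has d(S) = 3 and d_H(S) ∈ {2,3}, so φ(d_H(S)) = 4/3 = (4/9)d(S). By Proposition 5 and (1), we obtain a tour of cost at most
$$\tfrac23r(E)+\tfrac49\sum_S y_S\,d(S)\le\tfrac89c(E).$$

This holds for all c ≥ 0, with tours that use each edge at most twice. By the separation theorem, the all-8/9 vector dominates a convex combination of such tours.

Suppose the coordinate of an edge e in this combination is below 8/9. Adding two copies of e to all tours that omit e would raise it to at least 1. Doing so for a suitable fraction of them raises it to exactly 8/9. Repeat for each edge. ∎

## 4. Proof of Theorem 2 from Theorem 3

Let G = (V,E) have 2x_e copies of each edge e. It is 4-regular and 4-edge-connected, and all its cuts are even. By (1),
$$c\cdot x=\tfrac12c(E)=\tfrac12r(E)+\tfrac14\sum_S y_S\,d(S).$$

We construct two tours. For the first, apply Theorem 3 to the clusters with d(S) = 4, and then apply Proposition 5. The cost A of this tour satisfies
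$$A\le\tfrac23r(E)+\sum_{d(S)=4}\tfrac43\,y_S+\sum_{d(S)\ge6}\frac{d(S)+2}{3}\,y_S.$$

The second is the Christofides tour: a minimum spanning tree plus a cheapest T-join on its odd-degree vertices. By (2) with C = ∅, the tree costs at most Σ_S y_S. The join costs at most c(E)/4. So the cost B of this tour satisfies
$$B\le\tfrac14r(E)+\sum_S\Big(1+\frac{d(S)}8\Big)y_S.$$

Compare coefficients:

| Term | Bound for (3A + 4B)/7 | (10/7)c·x |
|---|---|---|
| r(E) | 3/7 | 5/7 |
| y_S with d(S) = 4 | 10/7 | 10/7 |
| y_S with d(S) = k ≥ 6 | (3k + 12)/14 | 5k/14 |

Since 3k + 12 ≤ 5k for k ≥ 6, we get min(A,B) ≤ (10/7)c·x. ∎

## 5. Proof of Theorem 3

We delete edges one at a time. Each deletion commits us to keeping up to two neighbouring edges, which from then on count double in cuts. The danger is that all four edges at some vertex become committed. We control this with a potential, the *load*, which never exceeds 4. Minimum cuts are handled by contraction and gluing, a technique also used in [3, 9, 11].

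### 5.1 Networks

A *network* is a graph in which each edge is *free* (capacity 1) or *fixed* (capacity 2), and each vertex is *open* or *closed*. Write cap(S) for the total capacity of δ(S). We require:

1. cap(S) ≥ 4 for every nonempty proper vertex set S.
2. Each open vertex has exactly four edges, divided into two *pairs*.
3. Each closed vertex has at most two free edges. If it has two, they form a pair.

Two free edges that form a pair at v are *partners at v*. A free edge at v with no partner there is *single at v*.

A *solution* is a set D of free edges such that:

* deleting D leaves a 2-edge-connected graph (capacities are ignored here);
* D contains no two partners;
* D contains an edge at every open vertex.

The *load* ℓ(v) of an open vertex is its number of fixed edges. The load of a closed vertex is 1 if it has exactly one free edge, and 0 otherwise. Put ℓ(S) = Σ_{v∈S} ℓ(v). A network is *light* if its total load is at most 4 and no vertex has load 4.

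**Proposition 7.** *Every light network has a solution.*

Call a set S, and its cut, *tight* if cap(S) = 4 and both S and its complement have at least two vertices. "Minimal" means inclusion-minimal. We need two facts.

**(F1)** *We have ℓ(S) ≡ cap(S) (mod 2), so tight sets have even load. A vertex with a single edge has positive load. A vertex of positive load has capacity at least 5.*

These follow from the definitions, because ℓ(v) and cap(v) both have the parity of the number of free edges at v.

**(F2)** *If an edge inside a minimal tight set Y lies in a tight cut δ(Z), then Y consists of the two ends of that edge, and both ends have capacity 4.*

Indeed, by minimality neither Z nor its complement is contained in Y. Uncrossing gives cap(Y∩Z) = cap(Y∖Z) = 4. By minimality, both sets are singletons.

### 5.2 Three operations

**Fixing.** Making a free edge fixed gives a network and raises the load of each end by at most 1. Every solution of the new network is a solution of the old one.

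**Removing.** A free edge e = vu is *removable* if it lies in no tight cut. To *remove* it, delete it, fix its partners at v and at u (where they exist), and declare v and u closed. At most two edges become fixed.

The result is a network. A cut through e with at least two vertices on each side had capacity at least 5. At each end of e, either a partner is fixed and the capacity is restored, or e was single there and the capacity was at least 5. If D is a solution of the new network, then D + e is a solution of the old one.

Call a free edge at v *good at v* if it is single at v or ℓ(v) = 2. Every vertex of load 1, 2 or 3 has a good edge.

**(F3)** *A removal raises the total load by at most 2. If the edge is good at one of its ends, the total load does not increase.*

To see this, account for the two ends separately. If e has a partner at v, the load of v becomes ℓ(v) mod 2, and fixing that partner adds at most 1 at its other end. If e is single at v, the load of v changes from 1, 2, 3 to 0, 1, 0, respectively. So each end contributes at most +1, and an end at which e is good contributes at most −1.

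**Splitting.** Let Y be a tight set of a network N, with complement X. Form N/Y and N/X by contracting Y and X, respectively, and deleting loops. If δ(Y) contains a fixed edge, it has zero or two free edges, and we declare the new vertices closed. Otherwise we declare them open and choose a pairing of δ(Y), the same in both networks.

The new vertices have load 0, and all other loads are unchanged. If Y is a minimal tight set, then N/X has no tight set.

**(F4)** *If solutions of N/Y and N/X agree on δ(Y), their union is a solution of N.*

Only 2-edge-connectivity needs proof. Let H be the remaining graph. It has two or three edges in δ(Y). Since H/X is 2-edge-connected, each component of H[Y] meets at least two of these edges, so H[Y] is connected. Likewise H[X] is connected. Thus H is connected, and cycles of H/X and H/Y extend to cycles of H. Hence every edge of H lies on a cycle.

### 5.3 Proof of Proposition 7

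The *size* of a network is its number of vertices plus its number of free edges. Assume that every light network of size less than m has a solution. We first derive two claims.

**Claim A.** *Let K be a network of size at most m, and let Y be a minimal tight set of load 0. The pairing in K/Y can be chosen so that:*

*(i) two free edges of δ(Y) with a common end in Y are partners at the new vertex;*

*(ii) every solution of K/Y extends, by edges inside Y, to a solution of K.*

*Proof.* No vertex v ∈ Y has three free edges in δ(Y). Such a vertex would be open with load 0, giving cap(Y − v) ≤ 2. So (i) can be arranged.

Let X be the complement of Y, and let s be the new vertex of K/X. This network has no tight set, and all its loads are 0. By (F1), its cuts with at least two vertices on each side have capacity at least 6.

Let D₁ be a solution of K/Y, and put R = D₁ ∩ δ(Y). Then |R| ≤ 2. In K/X, remove the edges of R one at a time, and then fix all remaining free edges at s.

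A second removal is legitimate. The first removal creates no tight cut. It also leaves the second edge free: the two edges are not partners at s, and hence by (i) they have no common end in Y.

The last step fixes nothing if |R| = 2. Otherwise it fixes at most one pair at s, which by then is closed, and so adds at most 2 to the load. By (F3), the final total load is at most 4.

Suppose some vertex z now has load 4. Then z ∈ Y and four edges were fixed. If δ(Y) has at most two free edges, at most two edges were fixed. So δ(Y) has four free edges, and R ≠ ∅. At most four edges were fixed, including all of δ(Y)∖R, so all of δ(Y)∖R is incident with z. If |R| = 1, these are three edges, which we excluded. If |R| = 2, they are two edges from different pairs, contradicting (i).

So the final network is light and has a solution. Adding R gives a solution of K/X that agrees with D₁ on δ(Y). Apply (F4). ∎

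**Claim B.** *Let K be a network of size less than m and total load at most 2.*

*(1) If no vertex has load 2, every free edge belongs to some solution.*

*(2) Of any two partners, at least one belongs to some solution.*

*Proof.* Consider the following procedure for a free edge e. While e lies in a tight cut, one side of that cut has load 0 by (F1). Contract a minimal tight subset of that side, using Claim A. The edge e survives, and no vertex of positive load is contracted. Once e is removable, remove it.

The resulting total load is at most 4. If the resulting network is light, it has a solution, which yields a solution of K containing e. So the procedure can fail only if all of the following hold:

* K has a vertex z of load 2;
* z is not an end of e;
* the removal fixes two edges, both incident with z.

This proves (1).

For (2), let a and b be partners at u. We may assume that K has a vertex z of load 2, necessarily unique, and that neither a nor b is incident with z.

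Suppose some minimal tight set of load 0 has neither a nor b inside it. Contract it using Claim A. By (i), a and b remain partners, and we finish by induction on the size of K. So assume there is no such set.

If a or b is removable, the procedure succeeds for that edge, since its partner at u is not incident with z.

Otherwise there is a tight cut, and hence a minimal tight set Y of load 0. Say a lies inside Y. By (F2), Y consists of the two ends of a, and the edges between them have total capacity (4 + 4 − 4)/2 = 2. So a has a parallel free edge a′.

Run the procedure for a. If u is never contracted, b is still a partner of a when a is removed. If u is contracted, then by (i) a′ is a partner of a from that moment on. Neither b nor a′ is incident with z, so the procedure succeeds. ∎

Now let N be a light network of size m, and suppose that it has no solution.

**Step 1: every tight set has load exactly 2.** A tight set of load 0 contains a minimal one, Y. Then N/Y is light and smaller, and Claim A gives a solution of N. So both sides of every tight cut have positive even load, and the total is at most 4.

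**Step 2: let v have maximum load, and let e = vu be removable and good at v. Then ℓ(v) = 2, and some vertex z ∉ {v,u} of load 2 has its two free edges ending at v and u.**

Removing e does not increase the total load. The result cannot be light, so it has a vertex z ∉ {v,u} of load 4. In N we have ℓ(z) ≤ ℓ(v) and ℓ(z) + ℓ(v) ≤ 4, so ℓ(z) ≤ 2. Hence the removal fixed two edges at z, and ℓ(z) = ℓ(v) = 2. These two edges are the partners of e at v and at u.

**Step 3: N has a tight set.** Suppose not, so that all free edges are removable. There is a free edge, since otherwise lightness excludes open vertices and ∅ is a solution.

If the total load is 0, removing any free edge gives a smaller light network, a contradiction. Otherwise apply Step 2 to a good edge at a vertex v of maximum load, obtaining z. The free edge vz is also good at v. Applying Step 2 to it gives a third vertex of load 2, which is impossible.

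**Step 4: there are a vertex v of maximum load and a minimal tight set Y containing v such that every good edge at v lies in δ(Y).**

Take v of maximum load, a tight set containing v, and a minimal tight subset Y of it. Both sets have load 2, so v ∈ Y and ℓ(v) ∈ {1,2}.

Suppose a good edge vu lies inside Y. Since cap(v) ≥ 5, it is removable by (F2). Step 2 shows that ℓ(v) = 2 and gives another vertex z of load 2 whose free edges both end in Y. As ℓ(Y) = 2, we have z ∉ Y. A minimal tight subset of the complement of Y has load 2, so it contains z, and both free edges of z leave it. Use z and this subset in place of v and Y.

**Step 5: split at Y.** Let X be the complement of Y. We choose two free edges a, b ∈ δ(Y).

* If ℓ(v) = 2, let a and b be the two free edges at v.
* If ℓ(v) = 1, let a be the single edge at v, and let v′ be the other vertex of Y with load 1. If δ(Y) has only two free edges, let b be the other one. If it has four, choose b ≠ a not incident with v′.

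The last choice is possible. Otherwise v′ would be open with three free edges in δ(Y) and one fixed edge inside Y, giving cap(Y − v′) = 3.

Split N at Y, making a and b partners at the new vertices. The network N/Y has total load 2. By Claim B, it has a solution D₁ containing a. Here we use part (1) if ℓ(v) = 1. If ℓ(v) = 2, we use part (2) and exchange the names of a and b if necessary.

The network N/X has no tight set. Remove a from it, and call the result K. The only edge that becomes fixed is b. Since a is good at v, the total load of K is at most 2.

If δ(Y) has only two free edges, take any solution of the light network K and add a. This gives a solution of N/X that agrees with D₁ on δ(Y).

Otherwise, let f and g be the other two edges of δ(Y). They are partners in K, and D₁ contains at most one of them. No vertex of K has load 2. Indeed, v and the new vertex are closed, and the vertices of Y − v had load at most 1. Among the latter, only an end of b can have gained load, and such an end had load 0.

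* If D₁ contains one of f and g, Claim B(1) gives a solution of K containing that edge, and therefore not the other.
* If D₁ contains neither, fix both in K. The new vertex again has load 0, the total load is at most 4, and every load is at most 3. This network is light, so it has a solution.

In either case, adding a gives a solution of N/X that agrees with D₁ on δ(Y). By (F4), N has a solution. This contradiction proves Proposition 7. ∎

In particular, Claim A holds for networks of every size.

### 5.4 Completing the proof of Theorem 3

View G as a network N with all edges free, all vertices open, and arbitrary pairings. All loads are 0. We show by induction on |V| that every such network has a solution D meeting δ(S) for all S ∈ 𝓛. Then H = G − D proves the theorem.

Every solution meets the cut of each single vertex, so discard the members of 𝓛 that are not tight. If none remain, apply Proposition 7.

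Otherwise let Y be a minimal tight subset of a minimal member of 𝓛. Every member of 𝓛 contains Y or is disjoint from it. Contract Y as in Claim A. Then N/Y is a smaller network of the same kind, and 𝓛 induces a laminar family in it with the same cuts. Apply induction, and extend the solution by Claim A(ii).

**Running time.** Each contradiction in Section 5.3 is an explicit reduction. It fixes or removes a free edge, or it splits a network into two networks, each of which is then solved once. A split preserves the sum of |V| − 2 over all pieces, and each new piece has at least three vertices. So there are fewer than |V| splits, and each duplicates at most four edges. The total number of operations is therefore O(|V|). Tight cuts can be listed by examining all sets of at most four edges, so the construction takes polynomial time. ∎
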